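\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.2cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\ka}{\kappa}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator{\dive}{div}

\begin{document}
\title{Optimal decay and long-time tail of a rigid body moving freely in a viscous compressible fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a rigid body of arbitrary shape moving freely in an isentropic viscous gas that fills the rest of $\R^3$. We first show that small data give a unique global strong solution. We then consider finite energy weak solutions of any size with integrable initial data, assuming that the adiabatic exponent exceeds $\frac32$ or that the density is bounded. For all of them, the velocity of the body is asymptotic to $\frac23(4\pi\mu t)^{-3/2}$ times the total momentum, and the position and orientation of the body converge. This establishes the long-time tail of linear hydrodynamics for the nonlinear system. The proof rests on Hardy's inequality, time weighted estimates, and a high-low frequency decomposition of the energy.
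\end{abstract}

\section{Introduction}
A solid that is pushed and then released in a viscous gas hands its momentum to the gas and slows down. This paper determines the law by which it does so.

Let $\cS\subset\R^3$ be a smooth bounded domain with connected exterior $\Omega$. It carries a mass density $\rho_\cS$, bounded above and below by positive constants, with center of mass at the origin. At time $t$ the body occupies $\cS(t)=h(t)+Q(t)\cS$, where $Q(t)\in SO(3)$, and the gas occupies the exterior $\Omega(t)$ of $\cS(t)$. The equations of motion are
\begin{equation}\label{fsi}
\left\{\begin{aligned}
&\rho_t+\dive(\rho u)=0,\qquad (\rho u)_t+\dive(\rho u\otimes u)=\dive\mathbb T\quad\text{in }\Omega(t),\\
&u=u_\cS:=h'+\omega\times(x-h)\quad\text{on }\pa\cS(t),\qquad Q'y=\omega\times Qy,\\
&M_\cS h''=\int_{\pa\cS(t)}\mathbb T\mathbf n,\qquad (Q\mathbb JQ^T\omega)'=\int_{\pa\cS(t)}(x-h)\times\mathbb T\mathbf n.
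\end{aligned}\right.
\end{equation}
Here $\rho$ and $u$ are the density and velocity of the gas. The angular velocity, mass, inertia tensor and outer normal of the body are $\omega$, $M_\cS$, $\mathbb J$ and $\mathbf n$. The stress is
\[
\mathbb T=\mathbb S-(p(\rho)-p(\rho_\infty))\mathbb I,\qquad \mathbb S=\mu(\na u+\na u^T)+\lambda(\dive u)\mathbb I,\qquad \mu>0,\quad 2\mu+3\lambda\ge0,
\]
and $p$ is a positive multiple of $\rho^\gamma$ with $\gamma>1$. We prescribe
\begin{equation}\label{data}
(\rho,u,h,h',Q,\omega)|_{t=0}=(\rho_0,u_0,0,h_1,\mathbb I,\omega_0),\qquad (\rho,u)\to(\rho_\infty,0)\ \text{ as }|x|\to\infty,
\end{equation}
with $\rho_\infty>0$. Units are chosen so that $\rho_\infty=1$, $p(\rho)=\rho^\gamma/\gamma$ and $\overline\cS\subset\{|x|<1\}$.

Alder and Wainwright \cite{AW} found that the velocity correlation of a particle in a fluid has an algebraic tail, of order $t^{-3/2}$ in three dimensions. Zwanzig and Bixon \cite{ZB} computed this tail for a sphere from the linearized compressible equations. We review what is known for nonlinear models.

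\textbf{Results in One Dimension and for Incompressible Fluids.}
V\'azquez and Zuazua \cite{VZ} described the large time behavior of a point mass in a Burgers fluid. Koike \cite{Ko} proved a $t^{-3/2}$ bound for the velocity of a point mass in a one-dimensional viscous gas. For an incompressible fluid, Ervedoza, Hillairet and Lacave \cite{EHL} treated a disk in the plane. Ervedoza, Maity and Tucsnak \cite{EMT} proved decay rates for a ball in $\R^3$ with small data, and deduced that it travels a finite distance. Bodies of arbitrary shape were studied, again for small data, by Galdi \cite{Ga} and by Maity and Tucsnak \cite{MT}.

\textbf{Results for Compressible Fluids in Three Dimensions.}
Outside a fixed obstacle, global small solutions go back to Matsumura and Nishida \cite{MN}; decay estimates and the maximal regularity approach are in \cite{KS,SE,Sh}. Bodies with prescribed motion are considered in \cite{KNN,CZ,ENO}. For a free body in a bounded container, weak solutions were constructed by Desjardins and Esteban \cite{DE} and by Feireisl \cite{Fe}. Strong solutions, local in time or global for small data in a container, were obtained in \cite{BG,HM,HMTT}. M\'acha and Ne\v casov\'a \cite{MaNe} constructed weak solutions for a self-propelled body in an unbounded domain.

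For \eqref{fsi} in the whole space, we know of no global theory of strong solutions and of no decay rate for the body. \textbf{\textit{Our purpose is to provide both, and to identify the leading term of the velocity of the body without any restriction on its shape or on the size of the solution.}}

We extend $\rho$ by $1$ and $u$ by $u_\cS$ inside $\cS(t)$. The true mass density $\varrho$ equals $\rho$ in $\Omega(t)$ and $\rho_\cS(Q^T(x-h))$ in $\cS(t)$. Put
\begin{gather*}
\sigma=\rho-1,\qquad m=\varrho u,\qquad \Pi(\rho)=\frac{\rho^\gamma-1-\gamma(\rho-1)}{\gamma(\gamma-1)},\qquad E(t)=\int\Big(\frac12\varrho|u|^2+\Pi(\rho)\Big)dx,\\
Lu=\mu\Delta u+(\mu+\lambda)\na\dive u,\qquad \fa(u,\phi)=\int\big(\mu\na u:\na\phi+(\mu+\lambda)\dive u\dive\phi\big)dx.
\end{gather*}
The initial values of $\sigma$, $m$ and $E$ are denoted by $\sigma_0$, $m_0$ and $E_0$.

\begin{defi}\label{weak}
Let $E_0<\infty$. A finite energy weak solution of \eqref{fsi}--\eqref{data} is a quadruple $(\rho,u,h,Q)$ with the following properties.
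\begin{itemize}
\item[(i)] $h$ and $Q$ are Lipschitz, with $h(0)=0$ and $Q(0)=\mathbb I$. We have $\rho\ge0$ and $u\in L^2_{loc}([0,\infty);H^1(\R^3))$, with $(\rho,u)=(1,u_\cS)$ in $\cS(t)$. Moreover $p(\rho)\in L^{1+\epsilon}_{loc}([0,\infty)\times\R^3)$ for some $\epsilon>0$.
\item[(ii)] $E\le E_0$ almost everywhere, and $E'+\fa(u,u)\le0$ in $\mathcal D'(0,\infty)$.
\item[(iii)] $\rho_t+\dive(\rho u)=0$ holds weakly in $[0,\infty)\times\R^3$ with initial value $\rho_0$. For every smooth $b$ that is constant for large arguments,
\[
b(\rho)_t+\dive(b(\rho)u)+(\rho b'(\rho)-b(\rho))\dive u=0\quad\text{in }\mathcal D'((0,\infty)\times\R^3).
\]
\item[(iv)] For every compactly supported Lipschitz field $\phi(t,x)$ that is a rigid velocity on $\cS(t)$,
\begin{equation}\label{mom}
\frac d{dt}\int m\cdot\phi\,dx=\int\big(m\cdot\phi_t+m\otimes u:\na\phi+(p(\rho)-p(1))\dive\phi\big)dx-\fa(u,\phi)
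\end{equation}
holds weakly in $t$, with initial value $\int m_0\cdot\phi(0)\,dx$.
\end{itemize}
\end{defi}

Our results are the following two theorems.

\begin{theo}\label{thm1}
Let $\gamma>1$. Suppose that $u_0=h_1+\omega_0\times x$ on $\pa\Omega$ and that
\[
\delta:=\|\sigma_0\|_{L^2\cap W^{1,4}(\Omega)}+\|u_0\|_{L^2\cap W^{3/2,4}(\Omega)}+|h_1|+|\omega_0|
\]
is small enough. Then \eqref{fsi}--\eqref{data} has a unique global strong solution, that is, a solution such that, locally in time,
\[
\sigma\in L^\infty_tW^{1,4}(\Omega(t)),\quad u\in L^4_tW^{2,4}(\Omega(t)),\quad u_t\in L^4_tL^4(\Omega(t)),\quad (h',\omega)\in W^{1,4}_t.
\]
It is a finite energy weak solution, and $\|\sigma(t)\|_{L^\infty}\le C\delta$ for all $t\ge0$.
\end{theo}

\begin{theo}\label{thm2}
Let $(\rho,u,h,Q)$ be any finite energy weak solution with $(\sigma_0,m_0)\in L^1(\R^3)$. Assume that $\gamma>\frac32$, or that $\gamma>1$ and $\rho$ is bounded. Put
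\[
m_*=\int_\Omega\rho_0u_0\,dx+M_\cS h_1,\qquad v_*=\frac23(4\pi\mu)^{-\frac32}\,m_*.
\]
Then, for $t$ outside a set of measure zero,
\begin{equation}\label{decay}
E(t)+|h'(t)|+|\omega(t)|\le C(1+t)^{-\frac32},
\end{equation}
and, as $t\to\infty$,
\begin{equation}\label{tail}
t^{\frac32}h'(t)\to v_*,\qquad t^{\frac32}\omega(t)\to0,\qquad t^3\int_{|x|<R}\big(\varrho|u-t^{-\frac32}v_*|^2+\Pi(\rho)\big)dx\to0
\end{equation}
for every $R>0$. In particular, there are $h_\infty\in\R^3$ and $Q_\infty\in SO(3)$ such that
\[
h(t)=h_\infty-2v_*t^{-\frac12}+o(t^{-\frac12}),\qquad Q(t)=Q_\infty+o(t^{-\frac12}).
\]
\end{theo}

\begin{rema}
The rate for $h'$ is exact whenever the total momentum $m_*$ is nonzero. In the original units, the leading term is $\frac2{3\rho_\infty}(4\pi\mu t/\rho_\infty)^{-3/2}m_*$. For given $m_*$, it does not depend on the shape or density of the body, on the sound speed, or on $\lambda$.
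\end{rema}

\begin{rema}
Theorem \ref{thm2} applies to the solutions of Theorem \ref{thm1} for all $\gamma>1$ when the data are integrable, with no smallness in $L^1$. For large data it is a statement about every solution in the class of Definition \ref{weak}, with vacuum allowed. We do not construct large solutions in this class, and the proof needs the energy inequality in the differential form (ii).
\end{rema}

\textbf{We now describe the strategy of the proof.}
It follows the scheme that Gao, Li and Yao \cite{GLY} used for a gas in a potential field. Spatially localized terms are controlled by Hardy's inequality. The cross term that recovers the dissipation of the density is restricted to high frequencies. The low frequencies are estimated by Duhamel's formula with time weights. We use this scheme, but none of the results of \cite{GLY}.

In \cite{GLY} the localized terms come from the potential and are small by hypothesis. Here they come from the body and are not small, so we extract smallness from the cut-off frequency $\ka$. The body exchanges momentum with the gas but creates none. Testing \eqref{mom} with plane waves that are flattened near the body therefore shows that the low frequencies $Z$ of $(\sigma,m)$ solve the linearized system in $\R^3$, with a source whose Fourier transform is $O(|\xi|F)$. Here $F$ is the energy plus local norms of the solution.

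The energy $Y$ of the solution relative to $Z$ is damped at the rate $\ka^2$, and it is driven essentially by $\ka^3F^2$. Thus $Y^{1/2}$ is of size $\ka^{1/2}F$. For a fixed small $\ka$, this gain gives \eqref{decay}. Letting $\ka\to0$ afterwards shows that the body moves with the linear flow, which gives \eqref{tail}.

Some other tools are also borrowed. Small frequency balls go back to Schonbek \cite{Sc}, and the relative energy is that of \cite{FJN}. Bogovskii cross terms were used for the decay of weak solutions in bounded domains in \cite{FZZ}. The local theory follows \cite{HM,HMTT,Sh}.

\textbf{Notation:} Integrals and norms without a domain are over $\R^3$, and $\|\cdot\|_q$ is the $L^q$ norm. We set $\widehat f(\xi)=\int e^{-ix\cdot\xi}f\,dx$, and $P_\ka$ is the Fourier projection onto $\{|\xi|\le\ka\}$. We write $K(t)=\{|x-h(t)|<3\}$, $D(t)=K(t)\cap\Omega(t)$ and $D=D(0)$. The positive constants $c$ and $C$ never depend on $t$ or $\ka$.

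Section \ref{pre} collects the tools, and Section \ref{main} proves both theorems.

\section{Preliminary}\label{pre}
We begin with three known results.

\begin{lemm}[Hardy inequality]\label{hardy}
For $f\in H^1(\R^3)$ and $x_0\in\R^3$, we have $\||x-x_0|^{-1}f\|_2\le2\|\na f\|_2$. Hence $\|f\|_{L^2(K(t))}\le6\|\na f\|_2$.
\end{lemm}

\begin{lemm}[Bogovskii operator, {\cite[Theorem 10.11]{FN}}]\label{bog}
There is a linear operator $\mathcal B$ with $\dive\mathcal Bg=g-\bar g$ in $D$, where $\bar g$ is the mean of $g$ over $D$, such that
\[
\|\mathcal Bg\|_{W^{1,q}_0(D)}\le C_q\|g\|_{L^q(D)}\quad(1<q<\infty),\qquad \|\mathcal Bg\|_{L^6(D)}\le C\|g\|_{(W^{1,6/5}(D))^*}.
\]
\end{lemm}

For a fixed obstacle, let $\mathcal A(\varsigma,v)=(-\dive v,-\na\varsigma+Lv)$ with $v|_{\pa\Omega}=0$. Set
\[
\mathcal X=W^{1,4}(\Omega)\times L^4(\Omega)^3,\qquad \mathcal Y=W^{1,4}(\Omega)\times\{v\in W^{3/2,4}(\Omega)^3:v|_{\pa\Omega}=0\}.
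\]

\begin{lemm}[\cite{ES,KS,SE}; see also \cite{Sh}]\label{fixed}
$\mathcal A$ generates an analytic semigroup on $\mathcal X$. For $V_0\in\mathcal Y$ and $f\in L^4(0,T;\mathcal X)$, the solution $V=(\varsigma,v)$ of $V_t=\mathcal AV+f$, $V(0)=V_0$, satisfies
\[
\|V\|_{\mathbb E_T}:=\|V_t\|_{L^4(0,T;\mathcal X)}+\|v\|_{L^4(0,T;W^{2,4})}+\sup_{[0,T]}\|V\|_{\mathcal Y}\le C_T\big(\|V_0\|_{\mathcal Y}+\|f\|_{L^4(0,T;\mathcal X)}\big),
\]
with $C_T$ nondecreasing in $T$. Moreover,
\begin{equation}\label{KSdecay}
\|e^{t\mathcal A}V_0\|_{\mathcal Y}\le Ct^{-\frac38}\big(\|V_0\|_{\mathcal X}+\|V_0\|_{L^2(\Omega)}\big),\qquad t\ge2.
\end{equation}
\end{lemm}
With $\mathcal X$ on the left, \eqref{KSdecay} is the $L^2$--$L^4$ decay estimate of \cite{KS,SE}. The form above follows because $e^{\mathcal A}$ maps $\mathcal X$ boundedly into $\mathcal Y$.

In the whole space, the same operator has the symbol
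\[
A(\xi)(s,w)=\big(-i\xi\cdot w,\,-i\xi s-\mu|\xi|^2w-(\mu+\lambda)\xi(\xi\cdot w)\big).
\]

\begin{lemm}\label{symbol}
Let $\nu=2\mu+\lambda$ and $0<\ka\le\min\{1,1/\nu\}$. Then $|e^{tA(\xi)}|\le Ce^{-c|\xi|^2t}$ for $|\xi|\le\ka$. If $\widehat Z_0$ is bounded and $\widehat Z_0(\xi)\to(\sigma_*,m_*)$ as $\xi\to0$, then, locally uniformly in $x$,
\[
\lim_{t\to\infty}\frac{t^{3/2}}{(2\pi)^3}\int_{|\xi|\le\ka}e^{ix\cdot\xi}e^{tA(\xi)}\widehat Z_0(\xi)\,d\xi=\Big(0,\frac23(4\pi\mu)^{-\frac32}m_*\Big).
\]
\end{lemm}
\begin{proof}
On vectors $w\perp\xi$, the symbol acts as $-\mu|\xi|^2$. On $(s,w\cdot\xi/|\xi|)$, it has the eigenvalues
\[
\lambda_\pm=-\tfrac\nu2|\xi|^2\pm i|\xi|\sqrt{1-\nu^2|\xi|^2/4},
\]
and its spectral projections are continuous functions of $|\xi|\in[0,1/\nu]$. This proves the bound.

Substitute $\xi=y/\sqrt t$ and use dominated convergence. The transverse part tends to
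\[
(2\pi)^{-3}\int e^{-\mu|y|^2}\Big(\mathbb I-\frac{y\otimes y}{|y|^2}\Big)m_*\,dy=\frac23(4\pi\mu)^{-\frac32}m_*.
\]
Since $t\lambda_\pm=-\frac\nu2|y|^2\pm i\sqrt t|y|+O(|y|^3/\sqrt t)$, the other two parts equal $\int e^{\pm i\sqrt t|y|}g_\pm(y)\,dy+o(1)$ with fixed $g_\pm\in L^1$. They tend to zero by the Riemann--Lebesgue lemma in the variable $|y|$.
\end{proof}

The last lemma concerns time weights. Put
\[
\theta(t)=1+\ka^2t,\qquad \langle f\rangle(t)=\Big(\ka^2\int_{(t-\ka^{-2})_+}^t f^2dr\Big)^{\frac12}.
\]

\begin{lemm}\label{conv}
Let $k>1$ and $0\le\alpha\le k$. If $\langle f\rangle\le M\theta^{-\alpha}$ on $[0,t]$, then
\[
\ka^2\int_0^t\theta(t-r)^{-k}|f(r)|\,dr\le CM\theta(t)^{-\alpha},\qquad \ka^2\int_0^te^{-c\ka^2(t-r)}f(r)^2dr\le CM^2\theta(t)^{-2\alpha}.
\]
\end{lemm}
\begin{proof}
Cut $[0,t]$ into intervals of length $\ka^{-2}$, starting from $t$. The first expression is at most $M\sum_{0\le j\le\ka^2t}(1+j)^{-k}(\theta(t)-j)^{-\alpha}$. Splitting this sum at $j=\ka^2t/2$ gives the bound. The second expression is treated in the same way.
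\end{proof}

\section{Optimal decay of the fluid-body system}\label{main}

\subsection{Global strong solutions}
Let $N(t)=\|\sigma\|_{W^{1,4}(\Omega(t))}+\|u\|_{W^{3/2,4}(\Omega(t))}+|h'|+|\omega|$, computed in a frame attached to the body.

\begin{lemm}\label{window}
There are $T,\delta_1,C_1>0$ with the following property. For compatible data with $N(0)\le\delta_1$ and $E_0<\infty$, there is a unique strong solution on $[0,T]$. It satisfies Definition \ref{weak}(ii) there, and
\begin{equation}\label{halving}
\sup_{[0,T]}N\le C_1N(0),\qquad N(T)\le\tfrac12N(0)+C_1E_0^{1/2}.
\end{equation}
\end{lemm}
\begin{proof}
\emph{Step 1: existence on a given interval $[0,T]$.}
Let $\Phi(t,y)$ be the flow of $u$, and put
\[
\varsigma=\sigma\circ\Phi,\qquad v=Q^Tu\circ\Phi,\qquad a=(\eta,\varpi)=(Q^Th',Q^T\omega).
\]
Then $Q'y=Q(\varpi\times y)$ and $\Phi=y+\int_0^tQv\,dr$. Let $\Lambda=(Q^TD\Phi)^{-1}$, and let a subscript $\Lambda$ mean that $\na$ is replaced by $\Lambda^T\na$. The system becomes
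\begin{gather*}
\varsigma_t+(1+\varsigma)\dive_\Lambda v=0,\qquad(1+\varsigma)(v_t+\varpi\times v)=\dive_\Lambda\mathbb T_\Lambda,\qquad v|_{\pa\Omega}=\eta+\varpi\times y,\\
M_\cS(\eta'+\varpi\times\eta)=\int_{\pa\Omega}\mathbb T_\Lambda\mathbf n,\qquad \mathbb J\varpi'+\varpi\times\mathbb J\varpi=\int_{\pa\Omega}y\times\mathbb T_\Lambda\mathbf n.
\end{gather*}
Choose $\ell_a\in C_c^\infty$, linear in $a$ and equal to $\eta+\varpi\times y$ near $\overline\cS$. With $V=(\varsigma,v-\ell_a)$, the equations read
\begin{equation}\label{lag}
V_t=\mathcal AV+(-\dive\ell_a,\,L\ell_a-\ell_{a'})+f,\qquad a'=\mathcal T(V,a)+g.
\end{equation}
Here $\mathcal T$ comes from the linearized force and torque, and $f,g$ collect the nonlinear terms. By the trace and interpolation inequalities, for every $\epsilon>0$,
\begin{equation}\label{trace}
|\mathcal T(V,a)|\le\epsilon\big(\|\varsigma\|_{W^{1,4}}+\|v\|_{W^{2,4}}\big)+C_\epsilon\|(\varsigma,v)\|_{L^2(D)}.
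\end{equation}

First regard $f$ and $g$ as given. For given $a$, solve the first equation of \eqref{lag} by Lemma \ref{fixed}, and define a new $a$ by the second. By \eqref{trace}, this map has Lipschitz constant at most $C\epsilon+C_\epsilon T_1^{1/4}$ in $W^{1,4}(0,T_1)$ for $T_1\le1$. It is thus a contraction for some fixed small $T_1$. By iteration, the linear problem is uniquely solvable on $[0,T]$, and
\[
\|(V,a)\|_T:=\|V\|_{\mathbb E_T}+\|a\|_{W^{1,4}(0,T)}\le C_T\big(N(0)+\|f\|_{L^4\mathcal X}+\|g\|_{L^4}\big).
\]

Now let $\|(V,a)\|_T$ be small. Since $W^{1,4}\subset L^\infty$,
\[
\|\Lambda-\mathbb I\|_{L^\infty L^\infty}+\|\na\Lambda\|_{L^\infty L^4}+\|\varsigma\|_{L^\infty L^\infty}+\|a\|_{L^\infty}\le C_T\|(V,a)\|_T.
\]
Every term of $f$ and $g$ contains one of these factors, multiplied by an expression that is linear in $(V,a)$. Hence
\[
\|f\|_{L^4\mathcal X}+\|g\|_{L^4}\le C_T\|(V,a)\|_T^2,
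\]
and the corresponding Lipschitz estimate holds. For $N(0)$ small depending on $T$, the contraction principle gives a solution with $\|(V,a)\|_T\le C_TN(0)$. The same Lipschitz estimate on short intervals gives uniqueness.

Extend $v$ rigidly into $\cS$. Then $\Phi-\mathrm{id}$ has small Lipschitz constant on $\R^3$, and $\Phi=h+Qy$ on $\cS$. So $\Phi$ maps $\Omega$ bijectively onto $\Omega(t)$. Since $D^2\Phi$ is small in $L^4(\Omega)$, the change of variables is bounded on $W^{1,4}$ and $W^{2,4}$, and by interpolation on $W^{3/2,4}$. These bounds are independent of $T$ once $C_TN(0)$ is small.

\emph{Step 2: energy.}
Let $\psi_R=e^{-(|x|/R-1)_+}$, with $R$ so large that $\psi_R=1$ near the body. Let $E^R$ be the energy with weight $\psi_R$. The boundary terms of the gas and the body cancel, so
\[
\frac d{dt}E^R+\int\psi_R\,\mathbb S:\na u\,dx=\int\Big[\Big(\frac12\rho|u|^2+\Pi(\rho)+p(\rho)-p(1)\Big)u-\mathbb Su\Big]\cdot\na\psi_R\,dx.
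\]
Since $|\mathbb S|^2\le C\,\mathbb S:\na u$, the right side is at most $CR^{-1}(E^R+\int\psi_R\,\mathbb S:\na u\,dx)$. Apply Gronwall's inequality between any two times and let $R\to\infty$. This gives the energy inequality with dissipation $\int\mathbb S:\na u\,dx$. In particular $u\in L^2$ and $Lu=\dive\mathbb S\in H^{-1}$. Hence $u\in H^1(\R^3)$, and the dissipation equals $\fa(u,u)$.

\emph{Step 3: choice of $T$.}
By Step 2, $|a|+\|(\varsigma,v)\|_{L^2(\Omega)}\le CE_0^{1/2}$. So \eqref{lag} and \eqref{trace} give
\[
\|a\|_{W^{1,4}(0,T)}\le C_T(\epsilon+N(0))N(0)+C_{T,\epsilon}E_0^{1/2}.
\]
Applying Lemma \ref{fixed} to the first equation of \eqref{lag}, we obtain
\[
N(T)\le\big(CT^{-\frac38}+C_T\epsilon+C_TN(0)\big)N(0)+C_{T,\epsilon}E_0^{1/2}.
\]
Choose $T$ large, then $\epsilon$ small, and then $\delta_1$ small.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm1}.}
The system is invariant under rigid changes of coordinates, so Lemma \ref{window} can be restarted at each time $kT$. Since $E$ does not increase, \eqref{halving} gives $N(kT)\le N(0)+2C_1E_0^{1/2}\le C\delta\le\delta_1$ for all $k$. The solution is therefore global, with $N\le C\delta$. Properties (i), (iii) and (iv) of Definition \ref{weak} follow from its regularity and integration by parts. \qed

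\subsection{Low frequency estimates}
From now on, the hypotheses of Theorem \ref{thm2} are in force. Constants may depend on the body, on $\mu,\lambda,\gamma$, on $E_0$ and on $\|(\sigma_0,m_0)\|_1$. When $\gamma\le\frac32$, they may also depend on $\sup\rho$. Pointwise statements in $t$ hold almost everywhere. We always take $\ka\le\ka_0$, where $\ka_0$ is a small constant of the same kind that is decreased finitely many times.

Put $\gamma_0=\min\{\gamma,2\}$ if $\gamma>\frac32$, and $\gamma_0=2$ otherwise. Define
\[
\cR(t)=\{|\sigma|>\tfrac12\}\subset\Omega(t),\qquad E_\cR=\int_\cR(1+\rho^\gamma)\,dx.
\]
We have $\Pi(\rho)\sim\sigma^2$ off $\cR$ and $\Pi(\rho)\sim1+\rho^\gamma$ on $\cR$. Therefore $|h'|+|\omega|\le C$, and
\begin{equation}\label{basic}
\int_\cR(1+\rho)^{\gamma_0}dx\le CE_\cR\le CE\le C,\qquad\|(\sigma,m)\|_{L^2(\cR^c)}^2+\|(\sigma,m)\|_{L^1(\cR)}\le CE.
\end{equation}
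The strength of the source will be measured by the $\ka$-independent quantity
\[
F(t)=E(t)+\|(\sigma,m)\|_{L^1(K(t))}+\|u\|_{L^1(K(t)\cup\cR(t))}.
\]
Note that $F\le C(1+\|\na u\|_2)$, so $F\in L^2_{loc}[0,\infty)$.

Fix a radial function $\zeta_0\in C_c^\infty(\{|x|<3\})$ equal to $1$ for $|x|\le2$, and put $\zeta=\zeta_0(x-h(t))$. Set
\[
q_\xi(t,x)=\zeta\,\big(e^{-ih(t)\cdot\xi}-e^{-ix\cdot\xi}\big).
\]
Then $e^{-ix\cdot\xi}+q_\xi$ is constant on the body, and $q_\xi$ is supported in $K(t)$. For $|\xi|\le1$,
\begin{equation}\label{qxi}
|q_\xi|+|\na q_\xi|+|\na^2q_\xi|+|\pa_tq_\xi|\le C|\xi|.
\end{equation}
We define the real-valued low frequency part $Z=(s,w)$ by
\[
s=P_\ka\sigma,\qquad\widehat w(\xi)=\mathbf 1_{|\xi|\le\ka}\Big(\widehat m(\xi)+\int m\,q_\xi\,dx\Big).
\]

\begin{lemm}\label{low}
For almost every $|\xi|\le\ka$,
\begin{gather}
|\widehat m-\widehat w|\le C|\xi|\,\|m\|_{L^1(K)},\qquad|\widehat u-\widehat w|\le CF,\label{close}\\
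\pa_t\widehat Z=A(\xi)\widehat Z+\widehat f,\qquad|\widehat f|\le C|\xi|F.\label{Zeq}
\end{gather}
Moreover, $|\widehat Z(0,\xi)|\le C$, and $\widehat Z(0,\xi)\to(\int\sigma_0\,dx,m_*)$ as $\xi\to0$.
\end{lemm}
\begin{proof}
The first bound in \eqref{close} follows from \eqref{qxi}. For the second, \eqref{basic} gives
\[
\|u-m\|_1\le\int_{\cR^c}|\sigma||u|\,dx+\int_\cR(|u|+|m|)\,dx+C\int_{\cS(t)}|u|\,dx\le CF.
\]
Also $\|\rho u-m\|_1\le CF$, since this difference is supported in the body. Thus the continuity equation gives the first component of \eqref{Zeq}.

For the other components, use \eqref{mom} with $\phi=(e^{-ix\cdot\xi}+q_\xi)\mathbf e$, where $\mathbf e$ is a constant vector. This is legitimate after integration against a test function of $\xi$ and a cut-off at infinity. Write
\[
p(\rho)-p(1)=\sigma+(\gamma-1)\Pi(\rho),\qquad-\fa(u,\phi)=\int u\cdot L\phi\,dx.
\]
The terms with $m\otimes u$ and $\Pi$ are $O(|\xi|E)$. By \eqref{qxi}, the remaining terms that contain $q_\xi$ are $O(|\xi|\,\|(\sigma,m,u)\|_{L^1(K)})$. What is left is the velocity component of $A(\xi)(\widehat\sigma,\widehat u)$, and \eqref{close} allows us to replace $\widehat u$ by $\widehat w$. The statements at $t=0$ follow from $(\sigma_0,m_0)\in L^1$ and \eqref{qxi}.
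\end{proof}

Put $X_j(t)=\int|\xi|^j|\widehat Z|\,d\xi$ for $j=0,1$. By \eqref{basic} and Lemma \ref{low},
\begin{equation}\label{Zbounds}
\begin{gathered}
\|\na^jZ\|_\infty\le X_j,\qquad X_1\le\ka X_0,\qquad X_0\le C\ka^{\frac32}\|Z\|_2,\\
\|Z\|_2\le CE^{\frac12},\qquad\|Z_t\|_\infty\le C(X_1+\ka^4F).
\end{gathered}
\end{equation}
In particular, $\|Z\|_\infty\le C\ka^{3/2}$ is as small as we wish. Duhamel's formula and Lemma \ref{symbol} give
\begin{align}
X_j(t)&\le C\ka^{3+j}\theta(t)^{-\frac{3+j}2}+C\ka^{4+j}\int_0^t\theta(t-r)^{-\frac{4+j}2}F(r)\,dr,\label{DX}\\
\|Z(t)\|_2&\le C\ka^{\frac32}\theta(t)^{-\frac34}+C\ka^{\frac52}\int_0^t\theta(t-r)^{-\frac54}F(r)\,dr.\label{DZ}
\end{align}

\subsection{Energy estimates}
Set $z=u-w$ and $G=\|\na z\|_2$. The energy relative to $Z$ is
\[
Y=\int\Big(\frac12\varrho|z|^2+\Pi(\rho)-\Pi(1+s)-\Pi'(1+s)(\sigma-s)\Big)dx.
\]
Several error terms will be collected in
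\[
\Xi=\|s\|_{L^\infty(\cS(t))}+\big(\ka^{\frac12}+E^{\frac16}\big)X_0\le CX_0.
\]
The main estimate of this subsection is the following.

\begin{prop}\label{high}
For $\ka\le\ka_0$ and almost every $t$,
\begin{equation}\label{key}
\begin{split}
Y(t)+\int_0^te^{-c\ka^2(t-r)}G^2dr\le{}& Ce^{-c\ka^2t}+C\,\Xi(t)^2\\
&+C\ka^2\int_0^te^{-c\ka^2(t-r)}\big(\ka F^2+\ka^{-5}X_1^2+\Xi^2\big)dr.
\end{split}
\end{equation}
\end{prop}

We first record some elementary bounds. Since $\|Z\|_\infty$ is small,
\begin{equation}\label{Yequiv}
Y\sim\int\varrho|z|^2dx+\int_{\cR^c}|\sigma-s|^2dx+E_\cR,\qquad Y\le CE\le C\big(Y+\|Z\|_2^2\big).
\end{equation}
Writing $u=z+w$ and $\sigma=(\sigma-s)+s$, we obtain from \eqref{Yequiv}, Lemma \ref{hardy} and $\|z\|_6\le CG$ that
\begin{equation}\label{local}
\begin{split}
\|(\sigma,m)\|_{L^1(K)}+|h'|+|\omega|&\le C\big(Y^{\frac12}+X_0\big),\\
\|u\|_{L^1(K\cup\cR)}+|h'|+|\omega|&\le C(G+X_0).
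\end{split}
\end{equation}
Finally, $\|\rho\|_{L^{3/2}(\cR)}\le C$, and $\|P_\ka z\|_2\le C\ka^{3/2}F$ by \eqref{close}. Hence
\begin{equation}\label{poinc}
\int\varrho|z|^2dx\le C\|z\|_{H^1}^2,\qquad\ka^2\|z\|_{H^1}^2\le2G^2+C\ka^5F^2.
\end{equation}

Proposition \ref{high} will follow from three lemmas. The first gives the dissipation of $z$.

\begin{lemm}\label{rel}
There is a function $Y^*$ with $|Y^*-Y|\le C\ka Y+C\Xi^2$ such that, in $\mathcal D'(0,\infty)$,
\[
\frac d{dt}Y^*+\mu G^2\le C\big(\ka^3F^2+\ka^{-3}X_1^2+\ka^2\Xi^2\big).
\]
\end{lemm}
\begin{proof}
Write $\Pi(1+s)=\frac12s^2+\Pi_3(s)$, so that $\Pi_3''(s)=O(|s|)$. Define
\[
Y^*=E-\frac12\|Z\|_2^2+\Gamma,\qquad\Gamma=\int\Big(\frac12(\varrho-1)|w|^2-\Pi_3(s)-\Pi_3'(s)(\sigma-s)\Big)dx.
\]
Since $\int s(\sigma-s)\,dx=0$, expanding $Y$ gives $Y-Y^*=\int(w-m)\cdot w\,dx$. By \eqref{close} and \eqref{local},
\[
|Y-Y^*|\le C\|m\|_{L^1(K)}X_1\le C\ka\big(Y^{\frac12}+X_0\big)X_0\le C\ka Y+C\Xi^2.
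\]

Next, \eqref{Zeq} gives $\frac12\frac d{dt}\|Z\|_2^2+\fa(w,w)=O(FX_1)$. By \eqref{close} we also have $|\fa(z,w)|\le CFX_1$. Use the energy inequality and the identity $\fa(u,u)-\fa(w,w)=\fa(z,z)+2\fa(z,w)$. This yields
\[
\frac d{dt}\Big(E-\frac12\|Z\|_2^2\Big)+\mu G^2\le CFX_1.
\]

The density of the body is transported rigidly, so $\varrho_t+\dive m=0$ in $\R^3$. Together with the equation for $\rho$, this gives
\[
\Gamma'=\int\Big(m\cdot\na\frac{|w|^2}2+(\varrho-1)w\cdot w_t-\Pi_3''(s)s_t(\sigma-s)-\Pi_3''(s)\rho u\cdot\na s\Big)dx.
\]
By \eqref{basic} and \eqref{Zbounds},
\[
\int\big(|m|+\rho|u|+|\sigma|+|s|\big)|Z|\,dx\le CE,\qquad\int_{\cS(t)}|\varrho-1||w|\,dx\le CX_0.
\]
Therefore
\[
|\Gamma'|\le CEX_1+C(E+X_0)\|Z_t\|_\infty\le C(F+X_0)(X_1+\ka^4F).
\]
Young's inequality and $\ka X_0^2\le\Xi^2$ finish the proof.
\end{proof}

To recover the dissipation of the density, we need a test field that vanishes on the body and whose divergence is essentially the high frequency part of the density. Fix a smooth nondecreasing function $b$ with $b(\rho)=\rho-1$ on $[0,\frac32]$, constant on $[2,\infty)$. We write $b$ for $b(\rho)$, and put
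\[
\beta=P_\ka b,\qquad\tau=b-\beta,\qquad\phi_0=\na\Delta^{-1}\tau,\qquad g=\dive(\zeta\phi_0)=\zeta\tau+\na\zeta\cdot\phi_0.
\]
Let $\mathcal B_t$ be the operator of Lemma \ref{bog} carried to $D(t)$ by the rigid motion:
\[
(\mathcal B_tg)(h+Qy)=Q\,\mathcal B[g(h+Q\,\cdot)](y).
\]
Extend $\mathcal B_tg$ by zero, and define
\[
\phi=(1-\zeta)\phi_0+\mathcal B_tg.
\]

\begin{lemm}\label{test}
The field $\phi$ vanishes on $\cS(t)$. In $\Omega(t)$ it satisfies $\dive\phi=\tau-\bar g\mathbf 1_{D(t)}$, where $\bar g$ is a constant with $|\bar g|\le C(\Xi+\ka^3Y^{1/2})$. Moreover,
\begin{gather}
\ka\|\phi\|_2+\|\phi\|_6\le CY^{\frac12},\qquad\|\na\phi\|_q\le C_qY^{\frac1q}\quad(2\le q<\infty),\label{phi1}\\
\|\phi_t\|_{L^2\cap L^6}\le C\big(\|z\|_{H^1}+\Xi+\ka Y^{\frac12}\big).\label{phi2}
\end{gather}
\end{lemm}
\begin{proof}
We have $\|b-\sigma\|_1\le CE_\cR\le CY^{1/2}$. Hence
\begin{equation}\label{beta}
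\|\beta-s\|_2\le C\ka^{\frac32}Y^{\frac12},\qquad\|\na^j(\beta-s)\|_\infty\le C\ka^{3+j}Y^{\frac12}\quad(j=0,1).
\end{equation}
With \eqref{Yequiv}, this shows that $\|\tau\|_2^2\le CY$ and $\|\tau\|_\infty\le C$.

The formula for $\dive\phi$ holds with $\bar g$ the mean of $g$ over $D(t)$. Since $b=0$ on the body,
\[
\int_{D(t)}g\,dx=-\int_{\cS(t)}\tau\,dx=\int_{\cS(t)}\beta\,dx,
\]
and \eqref{beta} gives the bound on $\bar g$.

The spectrum of $\tau$ lies in $\{|\xi|\ge\ka\}$, so $\|\phi_0\|_2\le\ka^{-1}\|\tau\|_2$. We also have $\|\na\phi_0\|_q\le C_q\|\tau\|_q$, and $\|\phi_0\|_{L^2(K)}\le C\|\tau\|_2$ by Hardy's inequality. These bounds, Lemma \ref{bog} and Sobolev's inequality give \eqref{phi1}.

We turn to \eqref{phi2}, and denote $\|z\|_{H^1}+\Xi+\ka Y^{1/2}$ by $H$. Note that $X_1\le\Xi$. The renormalized equation reads
\begin{equation}\label{ren}
b_t=-\dive w-\dive\big((1+b)z+bw\big)-d\,\dive u,\qquad d=\rho b'(\rho)-b-1.
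\end{equation}
Here $d$ is bounded and supported in $\cR$. Thus
\[
\|(1+b)z+bw\|_{L^2\cap L^6}\le C\big(\|z\|_{H^1}+E^{\frac16}X_0\big)\le CH,\qquad\|d\,\dive u\|_{L^{6/5}\cap L^2}\le C(G+X_1)\le CH.
\]
The operator $1-P_\ka$ annihilates $w$. It is uniformly bounded on $L^2\cap L^6$, because $\|P_\ka f\|_6\le C\ka\|f\|_2$. The operator $\na\Delta^{-1}\dive$ is bounded on $L^2\cap L^6$, and $\na\Delta^{-1}$ maps $L^{6/5}\cap L^2$ into $L^2\cap L^6$. Applying $\na\Delta^{-1}(1-P_\ka)$ and then $P_\ka$ to \eqref{ren}, and using \eqref{beta}, we find
\begin{equation}\label{phit0}
\|\pa_t\phi_0\|_{L^2\cap L^6}+\|\beta_t\|_{L^2(K)}+\|\na\beta\|_\infty\le CH.
\end{equation}

The terms caused by the motion of the body are bounded by \eqref{local} and \eqref{Yequiv}:
\begin{equation}\label{motion}
(|h'|+|\omega|)\big(\|\phi_0\|_{W^{1,6}}+\|\mathcal B_tg\|_{W^{1,6}}\big)\le C(G+X_0)E^{\frac16}\le CH.
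\end{equation}
It follows that $\|\pa_t((1-\zeta)\phi_0)\|_{L^2\cap L^6}\le CH$.

For the remaining part of $\phi$, let $\mathcal D=\pa_t+u_\cS\cdot\na$. Then
\[
\pa_t(\mathcal B_tg)=\mathcal B_t(\mathcal Dg)+\omega\times\mathcal B_tg-u_\cS\cdot\na\mathcal B_tg,
\]
and the last two terms are covered by \eqref{motion}. Since $\zeta_0$ is radial, $\mathcal D\zeta=0$, and so
\[
\mathcal Dg=\zeta\mathcal Db-\zeta\mathcal D\beta+\mathcal D(\na\zeta\cdot\phi_0).
\]
By \eqref{phit0} and \eqref{motion}, the last two terms here are bounded by $CH$ in $L^2(D(t))$. This space embeds into $(W^{1,6/5}(D(t)))^*$. For the first term, we have in $\R^3$
\[
\mathcal Db=-\dive\big((1+b)(u-u_\cS)\big)-d\,\dive u.
\]
The functions $b$, $d$ and $u-u_\cS$ vanish on the body. So this identity can be tested against functions that do not vanish on $\pa\cS(t)$, and no boundary term appears. By the Poincar\'e--Sobolev inequality,
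\[
\|\zeta\mathcal Db\|_{(W^{1,6/5}(D(t)))^*}\le C\|u-u_\cS\|_{L^6(K)}+C\|\dive u\|_{L^2(K)}\le C\|\na u\|_{L^2(K)}\le CH.
\]
Lemma \ref{bog} now gives $\|\mathcal B_t(\mathcal Dg)\|_6\le CH$. This function is supported in $K(t)$, so \eqref{phi2} follows.
\end{proof}

\begin{lemm}\label{cross}
The cross term $I=\int(m-w)\cdot\phi\,dx$ satisfies $\ka|I|\le C(Y+\Xi^2)$ and
\[
I'\ge cY-C\big(\|z\|_{H^1}^2+\Xi^2+\ka^3F^2\big).
\]
\end{lemm}
\begin{proof}
In $\Omega(t)$ we have $m-w=\rho z+\sigma w$. By \eqref{basic} and \eqref{phi1},
\begin{gather*}
\int\rho|\phi|^2dx\le C\|\phi\|_2^2+\|\rho\|_{L^{3/2}(\cR)}\|\phi\|_6^2\le C\ka^{-2}Y,\\
\|\sigma w\|_{L^2+L^{6/5}}\le C\Xi,\qquad\|\rho z\|_{L^2+L^{6/5}}\le C\|z\|_{H^1}.
\end{gather*}
The first two bounds give the estimate for $|I|$.

The field $\phi$ is admissible in \eqref{mom}. Indeed, $\phi$ and $\dive\phi$ lie in $L^\infty_t(L^2\cap L^\infty)$, so $\phi$ can be cut off at infinity. In the frame of the body, the cut-off field belongs, locally in time, to $L^\infty_tW^{1,q}_0(\Omega)\cap H^1_tL^6$ for all $q<\infty$. It can therefore be approximated by smooth fields supported in $\Omega$. The pressure term converges by Definition \ref{weak}(i), and the other terms converge by the H\"older estimates used in this proof.

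Subtracting the equation for $w$ in \eqref{Zeq}, whose source we call $f_2$, we get
\[
I'=\int(p(\rho)-p(1)-s)\dive\phi\,dx+\int(m-w)\cdot\phi_t\,dx+\int\rho u\otimes u:\na\phi\,dx-\fa(z,\phi)-\int f_2\cdot\phi\,dx.
\]
Call these terms $I_1,\dots,I_5$.

We start with $I_1$. On $\cR$, the factors $p(\rho)-p(1)-s$ and $\tau$ have the same sign, because $s$ and $\beta$ are uniformly small. Their product there is at least $c(1+\rho^\gamma)$. On $\Omega(t)\setminus\cR$,
\[
p(\rho)-p(1)-s=p(\rho)-p(1+s)+O(s^2),\qquad\tau=(\sigma-s)+(s-\beta),
\]
so the product is at least $c|\sigma-s|^2-Cs^4-C|s-\beta|^2$. We also have
\[
\|s\|_4^4\le CEX_0^2\le C\Xi^2,\qquad\int_{\cS(t)}|\sigma-s|^2dx\le C\Xi^2,\qquad\int_{D(t)}|p(\rho)-p(1)-s|\,dx\le C\big(Y^{\frac12}+\Xi\big).
\]
Combine these with \eqref{Yequiv}, \eqref{poinc}, \eqref{beta} and the bound on $\bar g$. For small $\ka$, the result is
\[
I_1\ge cY-C\|z\|_{H^1}^2-C\Xi^2.
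\]

By \eqref{phi2} and the bounds at the start of the proof,
\[
|I_2|\le C\big(\|z\|_{H^1}+\Xi\big)\big(\|z\|_{H^1}+\Xi+\ka Y^{\frac12}\big).
\]
For $I_3$, define $q\in[6,\infty)$ by $\frac1q=\frac23-\frac1{\gamma_0}$, which is possible because $\gamma_0>\frac32$. Using $|u|^2\le2|z|^2+2|w|^2$, we obtain
\begin{align*}
|I_3|&\le C\big(\|z\|_4^2+X_0\|w\|_2\big)\|\na\phi\|_2+C\|\rho\|_{L^{\gamma_0}(\cR)}\|z\|_6^2\|\na\phi\|_q+CX_0^2\|\rho\|_{L^{3/2}(\cR)}\|\na\phi\|_3\\
&\le C\|z\|_{H^1}^2+C\Xi Y^{\frac12}+C\Xi^2.
\end{align*}
Finally, by \eqref{Zeq} and \eqref{phi1},
\[
|I_4|+|I_5|\le C\big(G+\||\xi|^{-1}\widehat f_2\|_2\big)\|\na\phi\|_2\le C\big(G+\ka^{\frac32}F\big)Y^{\frac12}.
\]
Young's inequality completes the proof.
\end{proof}

\noindent\textbf{Proof of Proposition \ref{high}.}
Put $\mathcal E=Y^*-\epsilon\ka^2I$. By \eqref{poinc}, we can fix $\epsilon\in(0,1)$, independent of $\ka$, so that the term $C\epsilon\ka^2\|z\|_{H^1}^2$ is at most $\frac\mu2G^2+C\ka^5F^2$. For small $\ka$, Lemmas \ref{rel} and \ref{cross} give $|\mathcal E-Y|\le\frac12Y+C\Xi^2$ and
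\[
\mathcal E'+c\ka^2\mathcal E+cG^2\le C\ka^2\big(\ka F^2+\ka^{-5}X_1^2+\Xi^2\big)\quad\text{in }\mathcal D'(0,\infty).
\]
Since $\mathcal E\le C$ almost everywhere, integration gives \eqref{key}. \qed

\subsection{Optimal decay}

\begin{lemm}\label{rate}
The estimate \eqref{decay} holds, and
\begin{equation}\label{Frate}
\int_t^{t+1}F^2dr\le C(1+t)^{-3},\qquad t\ge0.
\end{equation}
\end{lemm}
\begin{proof}
Fix $T<\infty$. For $\alpha\in\{\frac34,\frac32\}$, let $M_\alpha=\sup_{[0,T]}\theta^\alpha\langle F\rangle$, which is finite. All bounds below are on $[0,T]$, with constants independent of $T$. By \eqref{DX}, \eqref{DZ} and Lemma \ref{conv},
\[
X_j\le C\big(\ka^{3+j}+\ka^{2+j}M_\alpha\big)\theta^{-\alpha},\qquad\|Z\|_2\le C\big(1+\ka^{\frac12}M_{3/4}\big)\theta^{-\frac34}.
\]
Insert the first bound into \eqref{key}, and recall that $\Xi\le CX_0$. This gives
\begin{equation}\label{YM}
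Y^{\frac12}+\langle G\rangle+X_0\le C\big(1+\ka^{\frac12}M_\alpha\big)\theta^{-\alpha}.
\end{equation}
By \eqref{local}, $F\le E+C(Y^{1/2}+G+X_0)$. Consequently,
\begin{equation}\label{MM}
M_\alpha\le\sup_{[0,T]}\theta^\alpha\langle E\rangle+C\big(1+\ka^{\frac12}M_\alpha\big).
\end{equation}

Take first $\alpha=\frac34$. By \eqref{Yequiv} and \eqref{YM},
\begin{equation}\label{EM}
E\le CE^{\frac12}\le C\big(Y^{\frac12}+\|Z\|_2\big)\le C\big(1+\ka^{\frac12}M_{3/4}\big)\theta^{-\frac34}.
\end{equation}
Hence $M_{3/4}\le C(1+\ka^{1/2}M_{3/4})$. Fix $\ka=\ka_1$ so small that $C\ka_1^{1/2}\le\frac12$, both here and in \eqref{MM}. Then $M_{3/4}\le C$, and the bound on $E^{1/2}$ in \eqref{EM} gives $E\le C\theta^{-3/2}$.

Now \eqref{MM} with $\alpha=\frac32$ gives $M_{3/2}\le C$. Since $\ka_1$ is a fixed constant and $T$ is arbitrary, \eqref{Frate} follows. The bound on $|h'|+|\omega|$ follows from \eqref{local} and \eqref{YM}.
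\end{proof}

\subsection{The long-time tail}
The constant in \eqref{Frate} does not involve $\ka$, so we may now let $\ka$ vary again. Limits in $t$ are taken outside a null set.

\begin{lemm}\label{limit}
For every $\ka\le\ka_0$ and every $R>0$,
\[
\limsup_{t\to\infty}\ \sup_{|x|\le R}\big|t^{\frac32}Z(t,x)-(0,v_*)\big|\le C\ka^2,\qquad\limsup_{t\to\infty}t^3Y(t)\le C\ka.
\]
\end{lemm}
\begin{proof}
By \eqref{Frate}, $F\in L^1(0,\infty)$. Splitting the integral at $r=t/2$, we find for $t\ge2$ and $j=0,1$ that
\begin{equation}\label{rem}
\ka^{4+j}\int_0^t\theta(t-r)^{-\frac{4+j}2}F(r)\,dr\le Ct^{-2-\frac j2}+C\ka^{2+j}t^{-\frac32}.
\end{equation}
For $j=0$, the left side bounds the $L^\infty$ norm of the Duhamel term of \eqref{Zeq}, up to a constant. Lemma \ref{symbol} describes the free term, whose initial value was identified in Lemma \ref{low}. This proves the first assertion.

By \eqref{DX} and \eqref{rem},
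\[
X_0\le Ct^{-\frac32},\qquad X_1\le Ct^{-2}+C\ka^3t^{-\frac32}.
\]
By Lemma \ref{rate}, the body stays in a bounded set and $E\to0$. The first assertion therefore gives $\limsup t^{3/2}\Xi\le C\ka^{1/2}$. Now multiply \eqref{key} by $t^3$ and let $t\to\infty$ with $\ka$ fixed. The times $r\le t/2$ contribute an exponentially small amount. On $[t/2,t]$, each of $\ka F^2$, $\ka^{-5}X_1^2$ and $\Xi^2$ contributes at most $C\ka$ in the limit.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{thm2}.}
Lemma \ref{rate} gives \eqref{decay}. By \eqref{Yequiv},
\[
\int_{|x|<R}\big(\varrho|u-t^{-\frac32}v_*|^2+\Pi(\rho)\big)dx\le CY+C_R\sup_{|x|\le R}\big|Z-(0,t^{-\frac32}v_*)\big|^2.
\]
By Lemma \ref{limit}, the upper limit of $t^3$ times the left side is at most $C_R\ka$. The left side does not depend on $\ka$. Letting $\ka\to0$ along a sequence proves the third limit in \eqref{tail}.

Choose $R$ so that the body always lies in $\{|x|<R\}$. Since $h$ is its center of mass,
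\[
\int_{\cS(t)}\varrho|u-t^{-\frac32}v_*|^2dx=M_\cS|h'-t^{-\frac32}v_*|^2+Q\mathbb JQ^T\omega\cdot\omega.
\]
The matrix $\mathbb J$ is positive definite, so the first two limits in \eqref{tail} follow. Integrating $h'$ and $Q'$ from $t$ to $\infty$ gives the expansions of $h$ and $Q$. \qed

\end{document}
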